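\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\og}{\overline g}
\newcommand{\oO}{\overline\Omega}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\sc Remark\rm}
\numberwithin{equation}{section}


\begin{document}

\title[Gluing with interpolated scalar curvature]{Localized gluing with interpolated scalar curvature: necessary and sufficient conditions}
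\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delay proved that a metric without static potentials can be glued to any nearby metric in such a way that the scalar curvature is interpolated. We remove both hypotheses in dimension $n\geq3$. Apart from one borderline case, in which the result has to be static, two arbitrary metrics can be so glued if and only if the minimum of the interpolated scalar curvature lies below a threshold. For a given gluing region, the threshold depends only on the metric and the mean curvature of the boundary. The main step is that on any manifold, every smooth function $F\leq R(g)$ is the scalar curvature of a metric which is $C^0$ close to $g$ and equal to $g$ off the support of $R(g)-F$. As applications, we attach Schwarzschild ends of any larger mass and Delaunay ends of any neck size.
\end{abstract}

\maketitle

\tableofcontents

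\section{Introduction}\label{sec:intro}

Localized gluing, introduced by Corvino \cite{Corvino} and developed in \cite{CorvSchoen}, \cite{CD}, joins two metrics across a compact region while controlling the scalar curvature. Delay \cite{Delay} showed that the scalar curvature of the result can be made to interpolate between those of the two metrics. He assumes that the metrics are close and that the linearized problem has no cokernel. Here we determine what happens without these assumptions.\\

We keep the setting of \cite{Delay}. Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\geq3$. Let $\Omega_1,\Omega_2,\Omega_3$ be smoothly bounded open sets with $\oO_1\subset\Omega_2$ and $\oO_2\subset\Omega_3$, such that $\Omega=\Omega_2\setminus\oO_1$ is relatively compact. We take $\Omega$ connected, as the problem splits over its components, and $\partial\Omega_1$, $\partial\Omega_2$ non empty. Fix a smooth cutoff $\chi$, with $\chi=1$ near $\oO_1$ and $\chi=0$ near $M\setminus\Omega_2$. For a smooth metric $\og$ on $\Omega_3\setminus\Omega_1$, put
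$$
g_\chi=\chi g+(1-\chi)\og,\qquad R_\chi=\chi R(g)+(1-\chi)R(\og).
$$
A {\it gluing} of $g$ and $\og$ is a metric $\widetilde g=g_\chi+h$, with $h$ smooth on $\Omega_3$ and supported in $\oO$, such that $R(\widetilde g)=R_\chi$.

With $\Delta=\nabla^*\nabla$, the linearized scalar curvature and its adjoint are
$$
P_gh=\div\div h+\Delta\Tr h-\langle\Ric(g),h\rangle,\qquad
P_g^*f=\Hess f+(\Delta f)g-f\Ric(g).
$$
The elements of the kernel $\cK$ of $P_g^*$ on $\Omega$ are the (static) {\it potentials}. A potential is {\it positive} if it is positive throughout $\Omega$. The metric $g$ is {\it non degenerate} if $\cK=0$. Theorem 1.1 of \cite{Delay} gives a gluing when $g$ is non degenerate and $\og$ is close to $g$.

For a metric $\gamma$ on $\oO$, let $H_\gamma$ be the mean curvature of $\partial\Omega$, with the sign that makes it positive when $\Omega$ is a Euclidean ball. Define
$$
\sigma(\gamma)=\sup\Big\{\min_{\oO}R(g')\ :\ g'|_{T\partial\Omega}=\gamma|_{T\partial\Omega},\ \ H_{g'}\geq H_\gamma\Big\}\in(-\infty,+\infty],
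$$
where $g'$ runs over the smooth metrics on $\oO$. Thus $\sigma(g_\chi)$ depends on $g$ and $\og$ only through the metric and the mean curvature that they induce on $\partial\Omega_1$ and on $\partial\Omega_2$ respectively. Our main result is:

\begin{theorem}\label{main}
Let $g$ and $\og$ be arbitrary.
\begin{enumerate}
\item[(a)] If $\min_{\oO}R_\chi<\sigma(g_\chi)$, there exists a gluing of $g$ and $\og$.
\item[(b)] If $\min_{\oO}R_\chi\geq\sigma(g_\chi)$ and $\widetilde g$ is a gluing, then $R_\chi\equiv\sigma(g_\chi)$ on $\Omega$ and $\widetilde g$ has a positive potential.
\end{enumerate}
In particular, when $R_\chi$ is not constant on $\Omega$, a gluing exists if and only if $\min_{\oO}R_\chi<\sigma(g_\chi)$.
\end{theorem}

This is a case of Theorem \ref{KW}, a localized version of the theorem of Kazdan and Warner \cite{KW} on closed manifolds. For an example with no closeness, let $g$ have constant scalar curvature and no positive potential on $\Omega$. By (b) with $\og=g$ we have $R(g)<\sigma(g)$. By (a), $g$ can then be glued to every $\og$ which induces the same metric on $\partial\Omega_2$ and has $H_{\og}\leq H_g$ there. We do not compute $\sigma$ in general, and in the borderline case $R_\chi\equiv\sigma(g_\chi)$ we obtain only the necessary condition (b).\\

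For nearby metrics we find exactly what should replace non degeneracy. We say that $g$ is {\it non degenerate to second order} if there is a smooth symmetric two tensor $w$, supported in $\oO$, such that
\begin{equation}\label{second}
P_gw=0,\qquad\int_\Omega f\,D^2R(g)(w,w)\,d\mu_g>0\ \text{ for every positive potential }f.
\end{equation}
This holds, with $w=0$, {\it whenever there is no positive potential}. For instance it holds on any domain of the round sphere which is not contained in a hemisphere, although $\cK$ then has the largest possible dimension.

\begin{theorem}\label{near}
In each statement below, the gluing is required to exist for all $\og$ in some $C^2(\oO)$ neighbourhood of $g$, and $C$ is independent of $\og$.
\begin{enumerate}
\item[(a)] There is a gluing if and only if $\min_{\oO}R(g)<\sigma(g)$.
\item[(b)] There is a gluing with $\|h\|_{C^1}\leq C\|\og-g\|_{C^2}^{1/2}$ if and only if $g$ is non degenerate to second order. One can then also arrange that $h\to0$ in $C^\infty$ when $\og\to g$ in $C^\infty$.
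\item[(c)] Let $1/2<\vartheta\leq1$. There is a gluing with $\|h\|_{C^1}\leq C\|\og-g\|_{C^2}^{\vartheta}$ if and only if $g$ is non degenerate.
\end{enumerate}
\end{theorem}

So potentials which change sign never obstruct the gluing. This contrasts with the local rigidity of small static domains proved by Qing and Yuan \cite{QY}.

Both theorems rest on the fact that an excess of scalar curvature can always be removed, exactly and without enlarging its support.

\begin{theorem}\label{lower}
Let $(M,g)$ be any smooth Riemannian manifold without boundary, of dimension $n\geq3$. Let $\rho\geq0$ be a smooth function and $\epsilon>0$ a continuous function on $M$. There is a smooth metric $g+h$ with
$$
R(g+h)=R(g)-\rho,\qquad |h|_g\leq\epsilon,\qquad|\nabla h|_g^2\leq C(n)(\rho+\epsilon),
$$
such that $h$ vanishes to infinite order at every point where $\rho$ does. In particular $\supp h=\supp\rho$.
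\end{theorem}

Lohkamp \cite{Lohkamp} solved this problem up to a small error in the scalar curvature and a small enlargement of the support; see also \cite{ART}. Wan \cite{Wan} recently obtained exact solutions, not localized, when $R(g)-\rho$ is a constant $\kappa$ and either $M$ is closed or $\kappa\leq0$. He left open the case $\kappa>0$ on open manifolds, which Theorem \ref{lower} settles. More generally, with Gromov's $C^0$ closure theorem \cite{Gromov}, it shows that for every smooth $F$ the $C^0_{\rm loc}$ closure of $\{R=F\}$ among smooth metrics is $\{R\geq F\}$.\\

We next consider asymptotically Euclidean (AE) metrics, defined in Section \ref{sec:AE}, and the annuli $A_{\lambda,4\lambda}=\{\lambda<|x|<4\lambda\}$. The cutoff on $A_{\lambda,4\lambda}$ is a dilate of a fixed one on $A_{1,4}$.

\begin{theorem}\label{AE}
Let $g$ and $\og$ be AE of order $\alpha>n/2-1$, with integrable scalar curvatures and with masses $m_{\og}>m_g$. For all large $\lambda$ there is a gluing of $g$ and $\og$ on $A_{\lambda,4\lambda}$. In particular $\og$ can be the Schwarzschild metric of any mass $m>m_g$ and any center.
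\end{theorem}

Unlike Theorem 1.2 of \cite{Delay}, this needs neither a parity condition nor $m_g\neq0$, and the outer metric is chosen in advance. It is a scalar curvature analogue, in all dimensions, of the obstruction-free gluing of three dimensional vacuum data due to Czimek and Rodnianski \cite{CR} and to Mao, Oh and Tao \cite{MOT}. In Section \ref{sec:AD} we glue an asymptotically Delaunay metric to a Delaunay end of arbitrary neck size (Theorem \ref{AD}).\\

Several of our tools are borrowed. Bogovskii operators are used for gluing in \cite{MOT}. The idea of compensating the cokernel with quadratic terms comes from \cite{CR} and \cite{MOT}; see also \cite{LL}, where compactly supported transverse traceless tensors serve this purpose. In \cite{MOT} the square of the distance to the flat metric must be small compared with the mass to be created. Proposition \ref{ball} below requires no such relation, and this is what allows us to iterate it over a covering, as Lohkamp does with his approximate deformations. The use of diffeomorphisms and $L^p$ approximation is due to Kazdan and Warner. The proof of Theorem \ref{main}(b) is in the spirit of Corvino's proof that minimal mass extensions are static.

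\section{Lowering the scalar curvature}\label{sec:lower}

This section proves Theorem \ref{lower}, first on an almost Euclidean ball and then by a covering argument.

\subsection{Spaces and operators}
Fix $p>n$. For a relatively compact Lipschitz domain $D$, let $X^k=X^k(D)$ be the space $W^{k,p}_0(D)$ of functions or tensor fields. Then $X^0=L^p$ and $X^{k+1}\subset C^k(\overline D)$. The space $X^\infty=\bigcap_kX^k$ consists of the fields whose extension by zero is smooth. We write $|z|_1=|z|+|\nabla z|$. Constants denoted by $C_k$ may depend on $k$ and on upper bounds for finitely many derivatives of the data.

The space $W^{k+1,p}$ is an algebra, stable under composition with smooth functions. Hence, if $\Phi$ is smooth and $\Phi(x,0,0)=0$, then
\begin{equation}\label{comp}
z\in X^{k+2}\ \Longrightarrow\ \Phi(\cdot,z,\nabla z)\in X^{k+1},\quad
\|\Phi(\cdot,z,\nabla z)\|_{X^{k+1}}\leq C\|z\|_{X^{k+2}},
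\end{equation}
where $C$ is bounded when $\Phi$ is bounded in $C^\infty$ and $z$ in $X^{k+2}$.

Given a reference metric $g$, with connection $\nabla$, we describe another metric $\gamma$ by the Landau--Lifshitz variable
$$
G=J\gamma^{-1},\qquad J=\det\gamma/\det g.
$$
Since $J=J(G)=(\det G\det g)^{1/(n-1)}$, this is a smooth and invertible pointwise change of unknown. It makes the scalar curvature equation semilinear: for any function $F$ (see Appendix \ref{app}),
\begin{equation}\label{semi}
\begin{split}
\cE(G,F):={}&J(G)\,(F-R(\gamma))\\
={}&\nabla_i\nabla_jG^{ij}-\Ric(g)_{ij}G^{ij}+\cB_G(\nabla G)+J(G)F,
\end{split}
\end{equation}
where $\cB_G$ is a quadratic form depending smoothly on $G$. Suppose that $g$ is the Euclidean metric $\delta$, and that $v$ is a compactly supported symmetric two tensor with zero trace and zero divergence (a TT tensor). Then
\begin{equation}\label{TT}
\int f\,\cB_\delta(\partial v)=\frac14\int f\,|\partial v|^2\qquad\text{for every affine function }f.
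\end{equation}
Every ball carries an infinite dimensional space of smooth TT tensors. These two facts are also proved in the appendix.

Now let $D\subset\R^n$ be bounded and convex, and let $\theta\in C_c^\infty(D)$ have integral one. The Bogovskii operator $T=(T^i)$ satisfies $\partial_iT^i\phi=\phi-\theta\int\phi$. For all $s\in\R$ and $1<q<\infty$, it maps the elements of the Bessel potential space $H^{s,q}(\R^n)$ supported in $\overline D$ boundedly to elements of $H^{s+1,q}(\R^n)$ supported in $\overline D$; see \cite{CM}. Set $S^{ij}=\frac12(T^iT^j+T^jT^i)$. Since $L^1(D)\subset H^{-1,q}$ for $q$ near $1$, we have
\begin{equation}\label{Sbound}
S:X^k\to X^{k+2}\ \text{ is bounded},\qquad\|S\phi\|_{W^{1,1}}\leq C\|\phi\|_{L^1}.
\end{equation}
Moreover
\begin{equation}\label{Sinv}
\partial_i\partial_jS^{ij}\phi=\phi-\theta\int\phi-\partial_j\theta\int T^j\phi,
\end{equation}
and $\int T^j\phi=\int x^j\theta\int\phi-\int x^j\phi$. So $\partial_i\partial_jS^{ij}\phi=\phi$ when $\phi$ is orthogonal to the affine functions.

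\subsection{Lowering on a ball}
Let $\Lambda=3n$ and $D=B(0,\Lambda)\subset\R^n$.

\begin{proposition}\label{ball}
There are $\epsilon_0,C>0$, depending only on $n$, with the following property. Let $\gamma$ be a smooth metric on $\overline D$, and let $\rho\geq0$ be smooth and supported in $\overline B(0,1)$. Assume that
$$
\|\gamma-\delta\|_{C^1}+\|R(\gamma)\|_{C^0}+\|\rho\|_{C^0}\leq\epsilon_0.
$$
Then there is $h\in X^\infty(D)$ such that $R(\gamma+h)=R(\gamma)-\rho$ and
$$
\|h\|_{C^1}\leq C\|\rho\|_{C^0}^{1/2},\qquad\|h\|_{C^{k+1}}\leq C_k\|\rho\|_{C^k}^{1/2}\quad\text{for all }k.
$$
\end{proposition}

\begin{proof}
We take $\delta$ as the reference metric. Let $G$ correspond to $\gamma$ and $G+z$ to $\gamma+h$. By \eqref{semi}, we have to solve
\begin{equation}\label{balleq}
\partial_i\partial_jz^{ij}+\cN(z)=J(G+z)\rho,
\end{equation}
where
$$
\cN(z)=\cB_{G+z}(\partial G+\partial z)-\cB_G(\partial G)+(J(G+z)-J(G))R(\gamma).
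$$
This is a pointwise function of $(z,\partial z)$. Let $Lz$ be its linear part. For small $|z|_1$ and $|z'|_1$, Taylor's formula gives $|Lz|\leq C\epsilon_0|z|_1$ and
\begin{align}
|\cN(z)-\cN(z')|&\leq C(\epsilon_0+|z|_1+|z'|_1)\,|z-z'|_1,\label{N1}\\
|\cN(z)-Lz-\cB_\delta(\partial z)|&\leq C(\epsilon_0+|z|_1)\,|z|_1^2.\label{N2}
\end{align}

{\it Step 1: solutions of the linearized equation.} Consider a regular simplex circumscribed about $B(0,2)$. Its vertices $p_0,\dots,p_n$ have norm $2n$, so they lie in $D$. Its barycentric coordinates $f_0,\dots,f_n$ form a basis of the affine functions, and
\begin{equation}\label{bary}
\frac1{2(n+1)}\leq f_b\leq\frac3{2(n+1)}\quad\text{on }\overline B(0,1).
\end{equation}
Fix disjoint balls $D_a\subset D$ around the $p_a$, so small that $|f_b-\delta_{ab}|\leq\frac1{4(n+1)^2}$ on $D_a$. Fix an $(n+2)$ dimensional space $V_a$ of smooth TT tensors supported in $D_a$. These choices depend only on $n$.

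For $v\in V_a$ and small $\epsilon_0$, the equation $\phi_v=-L(v+S\phi_v)$ has a unique solution in $L^\infty(D)$. It is linear in $v$, and $\|\phi_v\|_{L^\infty}\leq C\epsilon_0\|v\|_{C^1}$. Orthogonality of $\phi_v$ to the affine functions amounts to $n+1$ linear conditions on $v$. So it holds for some $v_a\in V_a$ with $\frac14\int|\partial v_a|^2=1$. The tensor $z_a=v_a+S\phi_{v_a}$ then satisfies
\begin{equation}\label{za}
\partial_i\partial_jz_a^{ij}+Lz_a=0,\qquad\|z_a-v_a\|_{C^1}\leq C\epsilon_0.
\end{equation}
The $v_a$ are bounded in every $C^k$ norm because $V_a$ has finite dimension. As $LS$ gains one derivative, induction gives $z_a\in X^\infty$ and $\|z_a\|_{X^k}\leq C_k$.

{\it Step 2: the nonlinear equation.} Let $m=\int\rho\leq C\epsilon_0$. We may assume $m>0$. For $s\in[0,1]^{n+1}$ set $y=\sum_a\sqrt{ms_a}\,z_a$, and consider the equation
\begin{equation}\label{fix}
\phi=J(G+z)\rho-\cN(z)+Ly,\qquad z=y+S\phi.
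\end{equation}
On the ball $\|\phi\|_{L^\infty}\leq\sqrt{\epsilon_0}$ we have $|z|_1\leq C\sqrt{\epsilon_0}$. By \eqref{N1}, the right hand side is bounded there by $C\epsilon_0$ and is $C\sqrt{\epsilon_0}$-Lipschitz in $\phi$. For small $\epsilon_0$ there is thus a unique solution $\phi=\phi(s)$ in this ball, and it is continuous in $s$.

The $v_a$ have disjoint supports, so $\cB_\delta(\partial y)=m\sum_as_a\cB_\delta(\partial v_a)+O(\epsilon_0m)$. Applying \eqref{N1} to $z$ and $y$, and \eqref{N2} to $y$, we find
\begin{equation}\label{point}
\Big|\phi-\rho+m\sum_as_a\cB_\delta(\partial v_a)\Big|\leq C\sqrt{\epsilon_0}\,\big(\rho+m+|S\phi|_1\big).
\end{equation}
Take the $L^\infty$ and the $L^1$ norms, and absorb the last term by \eqref{Sbound}. This gives
\begin{equation}\label{phib}
\|\phi\|_{L^\infty}\leq C\|\rho\|_{C^0},\qquad\|\phi\|_{L^1}\leq Cm.
\end{equation}
So the right hand side of \eqref{point} has integral at most $C\sqrt{\epsilon_0}\,m$.

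{\it Step 3: the choice of $s$.} Define $\Theta_b(s)=s_b+m^{-1}\int f_b\,\phi(s)$. By \eqref{TT} and \eqref{point},
$$
\Theta_b(s)=\frac1m\int f_b\,\rho+\sum_a\frac{s_a}4\int(\delta_{ab}-f_b)|\partial v_a|^2+O(\sqrt{\epsilon_0}).
$$
Since $\rho\geq0$, the first term obeys the bounds \eqref{bary}. The second is at most $\frac1{4(n+1)}$ in absolute value. For small $\epsilon_0$, the continuous map $\Theta$ therefore sends $[0,1]^{n+1}$ into itself, and it has a fixed point by Brouwer's theorem. For this $s$, the function $\phi$ is orthogonal to the affine functions. Then $\partial_i\partial_jz^{ij}=-Ly+\phi$ by \eqref{za}, and \eqref{fix} becomes \eqref{balleq}.

{\it Step 4: estimates.} From \eqref{phib} we get $\|z\|_{C^1}\leq C\|\rho\|_{C^0}^{1/2}$. If $\phi\in X^k$ then $z\in X^{k+2}$. So \eqref{fix} and \eqref{comp} show inductively that $\phi\in X^{k+1}$, with
$$
\|\phi\|_{X^{k+1}}\leq C_k\big(\|\rho\|_{C^{k+1}}+\sqrt m+\|\phi\|_{X^k}\big).
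$$
Hence $z\in X^\infty$ and $\|z\|_{X^{k+2}}\leq C_k\|\rho\|_{C^k}^{1/2}$. The same bounds follow for $h$.
\end{proof}

\subsection{Lowering on a manifold}

\begin{proof}[Proof of Theorem \ref{lower}]
We may assume that $M$ is connected and that $\epsilon\leq1/2$. Let $Z$ be the closed set where $\rho$ vanishes to infinite order, and let $U=M\setminus Z$. Balls and norms refer to $g$. By {\it rescaling} at $(x,r)$ we mean pulling back by $\xi\mapsto\exp_x(r\xi)$, and then multiplying metrics by $r^{-2}$ and curvature functions, such as $\rho$, by $r^2$.

{\it The covering.} Let $\ell=1/(10\Lambda)$, and let $\tau>0$ be a small constant depending only on $n$. Choose a positive continuous function $r_0\leq1$ on $M$ such that, for all $x$ and all $r\leq r_0(x)$:
\begin{itemize}
\item $\xi\mapsto\exp_x(r\xi)$ embeds $\overline B(0,4\Lambda)$, and there the rescaled metric $g$ is within $\tau$ of $\delta$ in $C^2$;
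\item $r\sqrt\rho\leq\tau\epsilon(x)$ and $\rho\leq\rho(x)+\epsilon(x)$ on $B(x,4\Lambda r)$.
\end{itemize}
Replacing $r_0(x)$ by $\inf_{x'}(r_0(x')+\ell\,d(x,x'))$, we may take $r_0$ to be $\ell$-Lipschitz. Put $r=\min(r_0,\ell\,d(\cdot,Z))$, with $r=r_0$ if $Z$ is empty. For $x\in U$ the ball $B_x=\overline B(x,\Lambda r(x))$ lies in $U$. Since $r$ is $\ell$-Lipschitz,
\begin{equation}\label{nb}
B_x\cap B_{x'}\neq\emptyset\ \Longrightarrow\ r(x')\leq\tfrac{11}9r(x)\ \text{ and }\ B_{x'}\subset B(x,4\Lambda r(x)).
\end{equation}

Take a maximal family of points $x_i\in U$ for which the balls $B(x_i,r_i/8)$ are disjoint, where $r_i=r(x_i)$. Write $B_i=B_{x_i}$. By \eqref{nb}, the balls $B(x_i,r_i/2)$ cover $U$. By \eqref{nb} and a comparison of volumes, each $B_x$ meets at most $N=N(n)$ of the $B_i$. So the family is locally finite in $U$, and it can be split into $N$ classes, each made of pairwise disjoint balls.

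Let $\zeta_i=\zeta(d(\cdot,x_i)/r_i)$, where $\zeta\geq0$ is smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Set $\eta_i=\zeta_i/\sum_j\zeta_j$.

{\it The construction.} We treat the classes one after the other. For each $B_i$ in the current class, we rescale at $(x_i,r_i)$ and apply Proposition \ref{ball} to the current metric and to $\eta_i\rho$. Scaling back, we get a correction $h_i$, supported in $B_i$, which lowers the scalar curvature by exactly $\eta_i\rho$ and satisfies
\begin{equation}\label{hi}
|h_i|+r_i|\nabla h_i|\leq C(n)\,r_i\sup_{B_i}\sqrt\rho.
\end{equation}
Let us check that the proposition applies. On $B_i$, the current metric differs from $g$ by at most $N$ earlier corrections. By \eqref{nb} and \eqref{hi}, each of them is $O(\tau)$ in $C^1$ after rescaling. The current scalar curvature lies between $R(g)-\rho$ and $R(g)$. So it is $O(\tau)$ after rescaling, and so is $\eta_i\rho$. It suffices to take $\tau$ small.

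We obtain a tensor $h=\sum h_i$, smooth on $U$, with $R(g+h)=R(g)-\rho$ on $U$. At $x\in U$, \eqref{nb} and \eqref{hi} give $|h|\leq C(n)\tau\epsilon(x)\leq\epsilon(x)$ and $|\nabla h|^2\leq C(n)(\rho(x)+\epsilon(x))$.

{\it Smoothness across $Z$.} We claim that for every compact $K\subset M$ and all $k,q\in\mathbb N$,
\begin{equation}\label{flat}
\|h_i\|_{C^k}\leq C(K,k,q)\,r_i^q\qquad\text{whenever }x_i\in K.
\end{equation}
For $x_i\in K$, either $r_i\geq\min_Kr_0$ or $d(x_i,Z)=r_i/\ell$. Also $|\nabla^k\eta_i|\leq C(K,k)r_i^{-k}$. By Taylor's formula at $Z$, the rescaled function $\eta_i\rho$ is thus $O(r_i^q)$ in $C^k$, for all $k$ and $q$.

We now argue by induction on the class, for all compact sets at once. If $x_i\in K$, the balls meeting $B_i$ have radii comparable to that of $B_i$, and their centers lie in the compact set $K'=\bigcup_{x\in K}\overline B(x,4\Lambda r_0(x))$. By \eqref{flat} for $K'$ and the earlier classes, the rescaled metrics to which Proposition \ref{ball} is applied are bounded in $C^\infty$. Its constants $C_k$ are therefore uniform for $x_i\in K$, and \eqref{flat} follows for the current class.

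The balls $B_i$ meeting $K$ also have their centers in $K'$, and $r_i\leq d(\cdot,Z)$ on $B_i$. So $|\nabla^kh|=O(d(\cdot,Z)^q)$ on $K\cap U$ for all $k$ and $q$. Hence $h$, extended by zero, is smooth on $M$ and vanishes to infinite order on $Z$. The equation then holds on $Z$ as well.
\end{proof}

\section{Gluing on a fixed set}\label{sec:fixed}

Up to Section \ref{sec:end}, $\oO$ is any compact connected manifold with non empty smooth boundary, $g$ is a smooth reference metric on it, and $X^k=X^k(\Omega)$.

We recall some standard facts on potentials (see \cite{Corvino}). The equation $P_g^*f=0$ gives
\begin{equation}\label{pot}
\Delta f=\frac{R(g)}{n-1}f,\qquad\Hess f=\Big(\Ric(g)-\frac{R(g)}{n-1}g\Big)f,\qquad f\,dR(g)=0.
\end{equation}
Thus distributional solutions are smooth, and $(f,df)$ solves a linear differential equation along every curve. It follows that $\cK$ is a finite dimensional subspace of $C^\infty(\oO)$, and that $f\equiv0$ if $f$ and $df$ vanish at the same point. In particular a non zero potential does not vanish on any open set, and it is positive as soon as it is non negative. Finally, $R(g)$ is constant if $\cK\neq0$.

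The variation of $G$ corresponding to a variation $h$ of $g$ is $z=(\Tr h)g-h$, with indices raised. In this variable,
$$
\cP z:=\nabla_i\nabla_jz^{ij}-\Ric(g)_{ij}z^{ij}+\frac{R(g)}{n-1}\Tr z=-P_gh.
$$

\subsection{Solving modulo the kernel}
We call {\it bump} a non negative function in $C_c^\infty(\Omega)$ which is not identically zero. Fix a bump $\omega$. The next two statements are an $L^p$ form of the usual first step in \cite{Corvino}, \cite{CD}, \cite{Delay}.

\begin{lemma}\label{lin}
There are linear maps $\cS$ and $\pi$, bounded from $X^k$ to $X^{k+2}$ and to $\cK$ respectively for every $k$, such that $\cP\cS\phi+\omega\,\pi\phi=\phi$. The potential $\pi\phi$ is determined by
\begin{equation}\label{pi}
\int_\Omega\omega\,(\pi\phi)f=\int_\Omega\phi f\qquad\text{for all }f\in\cK.
\end{equation}
\end{lemma}

\begin{proof}
Cover $\oO$ by finitely many coordinate balls and half balls. Let $(\eta_a)$ be a subordinate partition of unity, and let $S_a$ be the operator \eqref{Sbound} in the $a$-th chart. Put $\cS_0\phi=\sum_aS_a(\eta_a\phi)$. In each chart the principal part of $\cP$ is $\partial_i\partial_j$. So \eqref{Sinv} gives $\cP\cS_0=I+K$, with $K$ bounded from $X^k$ to $X^{k+1}$. In particular $I+K$ is Fredholm on $X^0$.

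It follows that $\cP(X^2)$ is closed in $X^0$. Its annihilator is $\cK$, on which the form $\int\omega f^2$ is positive definite. Hence $(z,f)\mapsto\cP z+\omega f$ maps $X^2\times\cK$ onto $X^0$. By density, it maps some finite dimensional space $E\subset C_c^\infty\times\cK$ onto a complement of the range of $I+K$. The map
$$
X^0\times E\to X^0,\qquad(\phi_0,z,f)\mapsto(I+K)\phi_0+\cP z+\omega f
$$
is then onto with finite dimensional kernel. So it has a bounded right inverse $\phi\mapsto(\phi_0,z,f)$. Set $\cS\phi=\cS_0\phi_0+z$ and $\pi\phi=f$. The bounds on $X^k$ follow by induction from $\phi_0=\phi-K\phi_0-\cP z-\omega f$. Integration against $\cK$ gives \eqref{pi}.
\end{proof}

\begin{proposition}\label{modker}
Let $\gamma$ be a smooth metric and $F$ a smooth function on $\oO$, with $\psi:=R(\gamma)-F\in X^\infty$. If $e:=\|\gamma-g\|_{W^{2,p}}+\|\psi\|_{L^p}$ is small enough, there are $h\in X^\infty$ and $f\in\cK$ such that
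$$
R(\gamma+h)=F+\omega f,\qquad\|f-\pi\psi\|_{C^0}\leq Ce\|\psi\|_{L^p},\qquad\|h\|_{C^1}\leq C\|\psi\|_{L^p}.
$$
The smallness condition and $C$ depend only on $\Omega,g,\omega,p$. Moreover $\|h\|_{C^{k+1}}\leq C_k\|\psi\|_{C^k}$ for all $k$.
\end{proposition}

\begin{proof}
Let $G$ correspond to $\gamma$. By \eqref{semi}, $\cE(G+z,R(\gamma))=\cP z+\cN(z)$, where now
\begin{multline*}
\cN(z)=\cB_{G+z}(\nabla G+\nabla z)-\cB_G(\nabla G)\\
+(J(G+z)-J(G))R(\gamma)-\frac{R(g)}{n-1}\Tr z.
\end{multline*}
With $z=\cS\phi$ and $f=\pi\phi$, the equation $\cE(G+z,F+\omega f)=0$ reads
\begin{equation}\label{fix2}
\phi=\psi-\cN(\cS\phi)+(J(G+\cS\phi)-1)(\psi-\omega\,\pi\phi).
\end{equation}
On the ball $\|\phi\|_{L^p}\leq2\|\psi\|_{L^p}$ we have $|z|_1\leq Ce$. The derivative of $\cN$ with respect to $(z,\nabla z)$ is then bounded pointwise by $C(e+|R(\gamma)-R(g)|)$, which is $O(e)$ in $L^p$. So the right hand side of \eqref{fix2} is $Ce$-Lipschitz on this ball. At $\phi=0$ it differs from $\psi$ by at most $Ce\|\psi\|_{L^p}$. The contraction principle gives a solution with $\|\phi-\psi\|_{L^p}\leq Ce\|\psi\|_{L^p}$, whence the first two estimates. By \eqref{fix2}, \eqref{comp} and induction, $\phi\in X^k$ and $\|\phi\|_{X^k}\leq C_k\|\psi\|_{X^k}$ for every $k$.
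\end{proof}

\subsection{Nearby metrics}
Thanks to Section \ref{sec:lower}, the error term need not vanish. It is enough to make it non negative.

\begin{proposition}\label{small}
Assume that $g$ satisfies \eqref{second} for some $w\in X^\infty$. Let $\gamma$ and $F$ be smooth on $\oO$, with $R(\gamma)-F\in X^\infty$. If $e:=\|\gamma-g\|_{C^2}+\|R(\gamma)-F\|_{C^0}$ is small enough, there is $h\in X^\infty$ such that
$$
R(\gamma+h)=F,\qquad\|h\|_{C^1}\leq C\sqrt e.
$$
Moreover $h\to0$ in $C^\infty$ when $(\gamma,F)\to(g,R(g))$ in $C^\infty$.
\end{proposition}

\begin{proof}
Let $q=\frac12D^2R(g)(w,w)$. We first show that there is a bump $\omega$ with
\begin{equation}\label{om}
\int_\Omega(q-\omega)f=0\qquad\text{for all }f\in\cK.
\end{equation}
The linear forms $f\mapsto\int\omega f$ given by bumps form a convex cone in $\cK^*$. Suppose that the form given by $q$ is not in this cone. By separation, there is $f\in\cK\setminus\{0\}$ with $\int\omega f\geq0\geq\int qf$ for all bumps $\omega$. Then $f$ is a positive potential, which contradicts \eqref{second}.

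Let $t=Ae$, where $A\geq1$ will be fixed below and $e$ is so small that $t$ is small. Put $\gamma'=\gamma+\sqrt t\,w$. Since $P_gw=0$, we have $P_\gamma w=O(e)$, and so
$$
\psi:=R(\gamma')-(F+t\omega)=t(q-\omega)+O(e+t^{3/2})\quad\text{in }C^0.
$$
Note that $\psi\in X^\infty$, and that $\pi(q-\omega)=0$ by \eqref{pi} and \eqref{om}. Proposition \ref{modker}, applied to $\gamma'$ and $F+t\omega$, gives $h'\in X^\infty$ and $f\in\cK$ with
$$
R(\gamma'+h')=F+\omega(t+f),\qquad\|h'\|_{C^1}\leq Ct,\qquad|f|\leq C'(e+t^{3/2}),
$$
where $C'\geq1$ does not depend on $A$. Take $A=2C'$. Then $|f|\leq t$ for small $e$. So $\rho=\omega(t+f)$ is non negative, and it is $O(e)$ in every $C^k$ norm.

Fix a finite cover of $\supp\omega$ by balls $B(x_i,r)$ with $\overline B(x_i,\Lambda r)\subset\Omega$. We take $r$ so small that $g$, rescaled at $(x_i,r)$, satisfies $\|g-\delta\|_{C^1}+\|R(g)\|_{C^0}\leq\epsilon_0/2$. Fix a subordinate partition of unity $(\eta_i)$ on $\supp\omega$. Starting from $\gamma'+h'$, we remove the functions $\eta_i\rho$ one at a time by Proposition \ref{ball}. At each step the metric is within $C\sqrt e$ of $g$ in $C^1$, and its scalar curvature is within $Ce$ of $R(g)$. So the proposition applies for small $e$. The final metric $\gamma+h$ has scalar curvature $F$, and $\|h\|_{C^1}\leq C\sqrt e$. The last assertion follows from the higher order estimates of Propositions \ref{modker} and \ref{ball}.
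\end{proof}

\subsection{Arbitrary metrics}
Given a metric $\gamma$ on $\oO$, let $u$ be a smooth function equal to the $\gamma$-distance to $\partial\Omega$ near the boundary. The formula for a conformal change gives
\begin{equation}\label{conf}
R(e^{-2tu^2}\gamma)=R(\gamma)+4(n-1)t\qquad\text{on }\partial\Omega.
\end{equation}

We will use the following theorem of Brendle, Marques and Neves \cite[Theorem 5]{BMN}. Let $g_1,g_2$ be smooth metrics on $\oO$, with $g_1=g_2$ and $H_{g_1}>H_{g_2}$ at each point of $\partial\Omega$. For any $\epsilon>0$ and any neighbourhood $U$ of $\partial\Omega$, there is a smooth metric equal to $g_1$ outside $U$ and to $g_2$ near $\partial\Omega$, whose scalar curvature is pointwise at least $\min(R(g_1),R(g_2))-\epsilon$.

\begin{lemma}\label{jet}
If $c<\sigma(\gamma)$, there is a smooth non degenerate metric $g'$ on $\oO$ with $\min R(g')>c$ and $g'-\gamma=O(u^2)$ near $\partial\Omega$.
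\end{lemma}

\begin{proof}
Let $g_1$ be a metric as in the definition of $\sigma(\gamma)$, with $\min R(g_1)>c$. We pull it back by a diffeomorphism which fixes $\partial\Omega$ pointwise and matches the unit normals. Then $g_1=\gamma$ at each point of $\partial\Omega$. Replacing $g_1$ by $e^{-2tu}g_1$, with $t>0$ small, raises $H_{g_1}$ by $(n-1)t$ and keeps $\min R(g_1)>c$.

By \eqref{conf}, for large $A$ the metric $g_2=e^{-2Au^2}\gamma$ has $R(g_2)>c$ on a closed collar of $\partial\Omega$. Also $H_{g_2}=H_\gamma<H_{g_1}$. The theorem just quoted gives a metric $g'$ with $\min R(g')>c$ and $g'=g_2$ near $\partial\Omega$. If $R(g')$ is constant, a small compactly supported conformal change makes it non constant. Then $g'$ is non degenerate.
\end{proof}

\begin{theorem}\label{KW}
Let $\gamma$ be a smooth metric and $F$ a smooth function on $\oO$, with $R(\gamma)-F\in X^\infty$.
\begin{enumerate}
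\item[(a)] If $\min F<\sigma(\gamma)$, there is a metric $\widetilde g\in\gamma+X^\infty$ with $R(\widetilde g)=F$.
\item[(b)] If $\min F\geq\sigma(\gamma)$ and $\widetilde g$ is such a metric, then $F\equiv\sigma(\gamma)$ and $\widetilde g$ has a positive potential.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Choose $c$ with $\min F<c<\sigma(\gamma)$. We take the metric $g'$ of Lemma \ref{jet} as the reference metric. For small $t>0$, let $U_t$ be the closed collar of $\gamma$-width $t$. Define $\gamma_t=g'$ outside $U_t$, and
$$
\gamma_t=g'+\zeta(u/t)(\gamma-g')\quad\text{on }U_t,
$$
where $0\leq\zeta\leq1$ is smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Then $\gamma_t=\gamma$ near $\partial\Omega$. Since $\gamma-g'=O(u^2)$, the $\gamma_t$ are bounded in $C^2$. Hence $\gamma_t\to g'$ in $W^{2,p}$ as $t\to0$.

There is a compactly supported diffeomorphism $\varphi=\varphi_t$ of $\Omega$ such that $\{F\circ\varphi\geq c\}$ has volume at most $t$. Indeed, take finitely many disjoint closed coordinate balls in $\Omega$ whose complement has volume at most $t$. As $\Omega$ is connected and $n\geq2$, some compactly supported diffeomorphism sends all their centers into the non empty open set $\{F<c\}\cap\Omega$. It suffices to precompose it with one that shrinks each ball close enough to its center.

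The compact set $E=U_t\cup\{F\circ\varphi\geq c\}$ has volume $O(t)$. Choose a smooth function $0\leq\beta\leq1$, equal to $1$ on $E$, whose support has volume $O(t)$. The function
$$
\psi=\beta\,(R(\gamma_t)-F\circ\varphi)
$$
equals $R(\gamma)-F$ near $\partial\Omega$, so it belongs to $X^\infty$. It is bounded independently of $t$, so it tends to $0$ in $L^p$. As $g'$ is non degenerate, Proposition \ref{modker} gives, for small $t$, a tensor $h\in X^\infty$ with
$$
R(\gamma_t+h)=R(\gamma_t)-\psi=F\circ\varphi+\rho,\qquad\rho=(1-\beta)(R(\gamma_t)-F\circ\varphi).
$$
Outside $E$ we have $R(\gamma_t)=R(g')>c>F\circ\varphi$. So $\rho$ is non negative, with compact support in $\Omega$. Theorem \ref{lower}, applied on $(\Omega,\gamma_t+h)$, gives a metric in $\gamma+X^\infty$ with scalar curvature $F\circ\varphi$. Since $\varphi$ is the identity near $\partial\Omega$, the pullback of this metric by $\varphi^{-1}$ is the required $\widetilde g$.

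(b) Suppose that $\widetilde g$ has no positive potential, and set $\gamma_t=e^{-2tu^2}\widetilde g$. By \eqref{conf}, the derivative of $R(\gamma_t)$ at $t=0$ equals $4(n-1)$ on $\partial\Omega$. So there is a bump $b$ such that $R(\gamma_t)+tb\geq F+t$ on $\oO$ for small $t>0$. Proposition \ref{small}, with reference metric $\widetilde g$ and $w=0$, gives $h\in X^\infty$ with $R(\gamma_t+h)=R(\gamma_t)+tb$. This metric agrees with $\gamma$ to first order along $\partial\Omega$. Thus $\sigma(\gamma)\geq\min F+t$, a contradiction.

So $\widetilde g$ has a positive potential, and $F=R(\widetilde g)$ is constant. The definition of $\sigma$ gives $F\leq\sigma(\gamma)$, and hence $F\equiv\sigma(\gamma)$.
\end{proof}

\begin{remark}
Suppose that $R(\gamma)$ is a constant $c$. If $\sigma(\gamma)>c$, for instance if $\gamma$ has no positive potential, then {\it every} $F\in c+X^\infty$ is the scalar curvature of a metric in $\gamma+X^\infty$. If $\sigma(\gamma)=c$, the functions $F\in c+X^\infty$ so obtained are exactly $c$ and those with $\min F<c$. Euclidean domains are of the second kind, because a metric with $R\geq0$ on a torus is flat \cite{GL}. In particular the condition in Theorem \ref{near}(a) can fail.
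\end{remark}

\subsection{The gluing}\label{sec:end}
We return to the setting of the introduction. The function $R(g_\chi)-R_\chi$ has compact support in $\Omega$. So Theorem \ref{main} is Theorem \ref{KW} with $\gamma=g_\chi$ and $F=R_\chi$.

\begin{proof}[Proof of Theorem \ref{near}]
{\it Sufficiency.} For (a), let $\min R(g)<c<\sigma(g)$, and let $g'$ be given by Lemma \ref{jet} for $\gamma=g$. If $\og$ is $C^2$ close to $g$, then $g'+g_\chi-g$ is a metric with scalar curvature greater than $c$, and $\min R_\chi<c$. This metric agrees with $g_\chi$ to first order along $\partial\Omega$. So $\min R_\chi<\sigma(g_\chi)$ and Theorem \ref{main} applies.

For (b) and (c), note that $\|R(g_\chi)-R_\chi\|_{C^0}\leq C\|\og-g\|_{C^2}$, and apply Propositions \ref{small} and \ref{modker} respectively.

{\it Necessity in (a).} Choose bumps $\omega$ and $b$, supported in $\{\chi=1\}$ and $\{\chi=0\}$ respectively. For small $t>0$, Proposition \ref{modker} gives metrics $\og_t\in g+X^\infty$ with $R(\og_t)=R(g)+tb+\omega f_t$ and with $\og_t-g=O(t)$ in every $C^k$ norm. For the pair $(g,\og_t)$ we have
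\begin{equation}\label{test}
g_\chi\in g+X^\infty,\qquad R_\chi=R(g)+tb.
\end{equation}
Suppose that $\min R(g)\geq\sigma(g)$. Theorem \ref{main}(b), with $\og=g$, shows that $R(g)\equiv\sigma(g)$. So the function $R_\chi$ in \eqref{test} is not constant, and its minimum is $\sigma(g)=\sigma(g_\chi)$. By Theorem \ref{main}, $g$ and $\og_t$ have no gluing.

{\it Necessity in (b).} By \eqref{semi} there is a pointwise quadratic form $Q$ in $(z,\nabla z)$ such that
\begin{equation}\label{exp}
\cE(g^{-1}+z,F)=\cP z+Q(z)+O(|z|_1^3)+(1+O(|z|))(F-R(g)).
\end{equation}
Let $z\in X^\infty$ satisfy $\cP z=0$. The metric corresponding to $g^{-1}+sz$ has the form $g+sw+s^2w'+O(s^3)$ with $w,w'\in X^\infty$, and its scalar curvature is $R(g)-s^2Q(z)+O(s^3)$. So $P_gw=0$, and for $f\in\cK$,
$$
\int fD^2R(g)(w,w)=-2\int fQ(z).
$$
It is thus enough to find such a $z$ with $\int fQ(z)<0$ for every positive potential $f$.

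By assumption, $g$ and $\og_t$ have a gluing which corresponds to $g^{-1}+z_t$, with $z_t\in X^\infty$ and $\|z_t\|_{C^1}=O(\sqrt t)$. By \eqref{test} and \eqref{exp},
$$
\cP z_t+Q(z_t)+tb=O(t^{3/2})\quad\text{in }C^0.
$$
In particular $\cP z_t=O(t)$. Also $\pi\cP z_t=0$ by \eqref{pi}. So $z=z_t-\cS\cP z_t\in X^\infty$ satisfies $\cP z=0$ and $\|z-z_t\|_{C^1}=O(t)$. For $f\in\cK$ of norm one, we get
$$
\int fQ(z)=-t\int fb+O(t^{3/2}).
$$
The non negative potentials of norm one form a compact set, on which $\int fb>0$. So $z$ has the required property for small $t$.

{\it Necessity in (c).} Let $f\in\cK\setminus\{0\}$. The function $\chi f$ vanishes on an open set but not identically, so it is not a potential. Hence there is a tensor $w\in C_c^\infty(\Omega)$ with $a:=\int\chi fP_gw\neq0$. For $\og=g+tw$ we have $R_\chi-R(g)=t(1-\chi)P_gw+O(t^2)$, so
$$
\int f\,(R_\chi-R(g))=-at+O(t^2).
$$
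A gluing with $\|h\|_{C^1}=O(t^\vartheta)$ would correspond to $g^{-1}+z$, with $z\in X^\infty$ and $\|z\|_{C^1}=o(\sqrt t)$. Integrating \eqref{exp} against $f$, with $F=R_\chi$, would then show that the same integral is $o(t)$. This is a contradiction.
\end{proof}

\begin{remark}
The restriction $n\geq3$ is needed. On $\{1<r<3\}$ consider the metrics $dr^2+a(r)^2d\theta^2$. The choices $a=r$ and $a=1+r/2$ give flat metrics $g$ and $\og$. The choice $a=r-(r-1)^2/8$ shows that $\sigma(g_\chi)>0=R_\chi$. Yet the Gauss--Bonnet formula excludes a gluing. It also excludes Theorem \ref{lower} on the plane.
\end{remark}

\section{Prescribed Schwarzschild end}\label{sec:AE}

A smooth metric $g$ on the exterior of a ball of $\R^n$ is AE of order $\alpha$ if $\partial^\beta(g-\delta)=O(|x|^{-\alpha-|\beta|})$ for $|\beta|\leq2$. Put $V(g)=(g-\delta)-\Tr_\delta(g-\delta)\,\delta$. Then
$$
R(g)=\partial_i\partial_jV(g)_{ij}+O(|x|^{-2\alpha-2}).
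$$
If $\alpha>n/2-1$ and $R(g)$ is integrable, then $\partial_i\partial_jV(g)_{ij}$ is integrable near infinity. So the mass
$$
m_g=\frac1{4|\mathbb S^{n-1}|}\lim_{\lambda\to\infty}\int_{|x|=\lambda}\partial_iV(g)_{ij}\,\nu^j
$$
exists, where $\nu$ is the outer unit normal. The normalization is that of \cite{Delay}.

\begin{proof}[Proof of Theorem \ref{AE}]
We work on $\Omega=A_{1,4}$ with reference metric $\delta$, so that $\cK$ is the space of affine functions. We fix a radial bump $\omega$. The rescaled metrics $g_\lambda$ and $\og_\lambda$, with components $g_{ij}(\lambda x)$ and $\og_{ij}(\lambda x)$, are $\delta+O(\lambda^{-\alpha})$ in $C^2(\oO)$. Set
$$
\gamma=\chi g_\lambda+(1-\chi)\og_\lambda,\qquad F=\chi R(g_\lambda)+(1-\chi)R(\og_\lambda),\qquad\psi=R(\gamma)-F.
$$
Let $W=V(\og)-V(g)$ and $W^\lambda(x)=W(\lambda x)$. Then
$$
\psi=\partial_i\partial_j\big((1-\chi)W^\lambda_{ij}\big)-(1-\chi)\,\partial_i\partial_jW^\lambda_{ij}+O(\lambda^{-2\alpha}).
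$$
The last two terms are $o(\lambda^{2-n})$ in $L^1(\Omega)$, because $\partial_i\partial_jW_{ij}$ is integrable and $2\alpha>n-2$. Integrating the first term by parts, we obtain
\begin{align*}
\int_\Omega\psi&=4|\mathbb S^{n-1}|\,\lambda^{2-n}(m_{\og}-m_g)+o(\lambda^{2-n}),\\
\int_\Omega x^l\psi&=\lambda^{1-n}\int_{|x|=4\lambda}(x^l\partial_iW_{ij}-W_{lj})\nu^j+o(\lambda^{2-n}).
\end{align*}
Up to an additive constant, the last flux equals $\int_{\lambda_0<|x|<4\lambda}x^l\partial_i\partial_jW_{ij}$ for a fixed $\lambda_0$. This is $o(\lambda)$ by dominated convergence, so $\int x^l\psi=o(\lambda^{2-n})$. Since $\omega$ is radial, \eqref{pi} gives
$$
\pi\psi=c\,\lambda^{2-n}(m_{\og}-m_g+o(1))\quad\text{on }\oO,
$$
for a constant $c>0$.

Proposition \ref{modker} now gives $h\in X^\infty$ with $R(\gamma+h)=F+\omega f$, where $f-\pi\psi=O(\lambda^{-2\alpha})=o(\lambda^{2-n})$. So $f>0$ for large $\lambda$. We remove $\omega f$ by Theorem \ref{lower} and scale back.
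\end{proof}

\section{Prescribed Delaunay end}\label{sec:AD}

Let $(\Sigma,\mathring h)$ be a closed connected $(n-1)$ dimensional manifold with scalar curvature $(n-1)(n-2)$. For $0<\epsilon\leq\epsilon_*:=\left(\frac{n-2}n\right)^{(n-2)/4}$, let $u_\epsilon(y)$ solve
$$
u''-\frac{(n-2)^2}4u+\frac{n(n-2)}4u^{\frac{n+2}{n-2}}=0,\qquad u(0)=\epsilon,\quad u'(0)=0.
$$
This solution is positive, even and periodic. The Delaunay metric of neck size $\epsilon$ is $\mathring g_\epsilon=u_\epsilon^{4/(n-2)}(dy^2+\mathring h)$ on $\R\times\Sigma$. It has scalar curvature $n(n-1)$, and it is a cylinder for $\epsilon=\epsilon_*$.

In \cite{ChrPol} and \cite{Delay} the neck size of the new end is an unknown, which is adjusted to cancel the cokernel. We show that it can be prescribed.

\begin{theorem}\label{AD}
Let $g$ be a smooth metric on $[0,\infty)\times\Sigma$ such that $g-\mathring g_\epsilon$ tends to zero at infinity together with two derivatives. Let $\epsilon'\in(0,\epsilon_*]$ be arbitrary. There is a smooth metric $\widetilde g$, equal to $g$ on any prescribed compact set and to a translate of $\mathring g_{\epsilon'}$ near infinity, such that
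$$
R(\widetilde g)=\chi R(g)+(1-\chi)n(n-1)
$$
for some compactly supported cutoff $0\leq\chi\leq1$. If $\epsilon'=\epsilon$, no translation is needed.
\end{theorem}

\begin{proof}
For large $L$, the metric $\mathring g_\epsilon$ has no positive potential on $\Omega=(0,L)\times\Sigma$. Indeed, such a potential $f$ would solve $\Delta f=nf$ by \eqref{pot}. Multiplying by $\varphi^2/f$ and integrating, we would get $\int|d\varphi|^2\geq n\int\varphi^2$ for all $\varphi\in C_c^\infty(\Omega)$. This fails for $\varphi=\varphi_0(y/L)$, with $0\neq\varphi_0\in C_c^\infty(0,1)$ and $L$ large, since $u_\epsilon$ lies between two positive constants.

By Proposition \ref{small}, any two metrics which are $C^2$ close to $\mathring g_\epsilon$ on $\oO$ therefore have a gluing. We apply this to $g$, translated by a large multiple of a period, and to $\mathring g_\epsilon$. This proves the theorem for $\epsilon'=\epsilon$.

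Now write $\epsilon\sim\epsilon'$ if there is a metric on $\R\times\Sigma$, with scalar curvature $n(n-1)$, which is a translate of $\mathring g_\epsilon$ near $-\infty$ and a translate of $\mathring g_{\epsilon'}$ near $+\infty$. This relation is symmetric because the $u_\epsilon$ are even, and transitive because they are periodic. Its classes are open by the previous paragraph, since $\mathring g_{\epsilon'}\to\mathring g_\epsilon$ in $C^2(\oO)$ as $\epsilon'\to\epsilon$. As $(0,\epsilon_*]$ is connected, there is only one class. It remains to insert a metric realizing $\epsilon\sim\epsilon'$ far out in the exactly Delaunay end already obtained.
\end{proof}

\section{Appendix: Scalar curvature and TT tensors}\label{app}

We prove here the elementary facts used in Section \ref{sec:lower}.\\

Expressing the connection of $\gamma$ in terms of that of $g$, one finds
$$
R(\gamma)=\gamma^{ij}\Ric(g)_{ij}+(\gamma^{ik}\gamma^{jl}-\gamma^{ij}\gamma^{kl})\nabla_i\nabla_j\gamma_{kl}+\cdots,
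$$
where the dots stand for a quadratic form in $\nabla\gamma$ whose coefficients are smooth in $\gamma$. On the other hand,
$$
\nabla_jG^{ij}=-J(\gamma^{ik}\gamma^{jl}-\gamma^{ij}\gamma^{kl})\nabla_j\gamma_{kl}.
$$
So $JR(\gamma)+\nabla_i\nabla_jG^{ij}-\Ric(g)_{ij}G^{ij}$ is a quadratic form in $\nabla\gamma$, or equivalently in $\nabla G$. Calling it $-\cB_G(\nabla G)$, we get \eqref{semi}.

For $g=\delta$, the form $\cB_\delta$ is a linear combination of complete contractions. If all traces of $\partial v$ vanish, only two of them remain:
$$
\cB_\delta(\partial v)=c_1|\partial v|^2+c_2\,\partial_kv^{ij}\partial_iv^{kj}.
$$
For a TT tensor, $\partial_kv^{ij}\partial_iv^{kj}=\partial_i\partial_k(v^{ij}v^{kj})$, which integrates to zero against affine functions. To find $c_1$, take
$$
\gamma=dx_1^2+e^{2x_1}dx_2^2+e^{-2x_1}dx_3^2+dx_4^2+\dots+dx_n^2.
$$
Here $R(\gamma)=-2$, $J=1$ and $\partial_i\partial_jG^{ij}=0$. At the origin $G=\delta$, all traces of $\partial G$ vanish, $|\partial G|^2=8$ and $\partial_kG^{ij}\partial_iG^{kj}=0$. So $c_1=1/4$, which proves \eqref{TT}.

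Finally, consider the vectors of operators
$$
a=(\partial_2,-\partial_1,0,\dots,0),\qquad b=(\partial_1\partial_3,\ \partial_2\partial_3,\ -\partial_1^2-\partial_2^2,\ 0,\dots,0).
$$
They satisfy $\partial\cdot a=\partial\cdot b=a\cdot b=0$. Hence $v^{ij}=(a^ib^j+a^jb^i)\varphi$ is a TT tensor for every $\varphi\in C_c^\infty(\R^n)$. The map $\varphi\mapsto v$ does not enlarge supports. It is injective, as the Fourier transform of $v^{13}=-\partial_2(\partial_1^2+\partial_2^2)\varphi$ shows. So every ball carries an infinite dimensional space of TT tensors.

\begin{thebibliography}{99}

\bibitem{ART} F. Aliouane, L. Rifford and M. Theilli\`ere, \emph{Almost prescribing scalar curvature by mixed convex integration}, arXiv:2505.08384.

\bibitem{BMN} S. Brendle, F. C. Marques and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. \textbf{185} (2011), 175--197.

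\bibitem{CD} P. T. Chru\'sciel and E. Delay, \emph{On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications}, M\'em. Soc. Math. Fr. \textbf{94} (2003).

\bibitem{ChrPol} P. T. Chru\'sciel and D. Pollack, \emph{Singular Yamabe metrics and initial data with exactly Kottler--Schwarzschild--de Sitter ends}, Ann. Henri Poincar\'e \textbf{9} (2008), 639--654.

\bibitem{Corvino} J. Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.

\bibitem{CorvSchoen} J. Corvino and R. Schoen, \emph{On the asymptotics for the vacuum Einstein constraint equations}, J. Differential Geom. \textbf{73} (2006), 185--217.

\bibitem{CM} M. Costabel and A. McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. \textbf{265} (2010), 297--320.

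\bibitem{CR} S. Czimek and I. Rodnianski, \emph{Obstruction-free gluing for the Einstein equations}, arXiv:2210.09663.

\bibitem{Delay} E. Delay, \emph{Localized gluing of Riemannian metrics in interpolating their scalar curvature}, Differential Geom. Appl. \textbf{29} (2011), 433--439.

\bibitem{Gromov} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. \textbf{12} (2014), 1109--1156.

\bibitem{GL} M. Gromov and H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. \textbf{111} (1980), 209--230.

\bibitem{KW} J. L. Kazdan and F. W. Warner, \emph{A direct approach to the determination of Gaussian and scalar curvature functions}, Invent. Math. \textbf{28} (1975), 227--230.

\bibitem{LL} B. Le Floch and P. G. LeFloch, \emph{The seeds and silhouettes of optimal gravitational shielding}, arXiv:2610.39262.

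\bibitem{Lohkamp} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. \textbf{313} (1999), 385--407.

\bibitem{MOT} Y. Mao, S.-J. Oh and Z. Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.

\bibitem{QY} J. Qing and W. Yuan, \emph{On scalar curvature rigidity of vacuum static spaces}, Math. Ann. \textbf{365} (2016), 1257--1277.

\bibitem{Wan} J. Wan, \emph{Scalar curvature flexibility in the Riemannian Burnett compactness class}, arXiv:2608.08707.

\end{thebibliography}

\end{document}
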